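\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{nota}[thm]{Notation}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\td}{trdeg}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{A zero--one law for $\exists\forall$-definable sets in $\CC(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The classical approach to the undecidability of $\operatorname{Th}(\CC(t))$ asks for a definition of a valuation ring. We show that no Boolean combination of $\exists\forall$ formulas defines a nontrivial valuation ring, or $\CC[t]$. This remains so after adding predicates for all subsets of all $\CC^n$ and for all countable relations. The reason is that sufficiently general points of a rationally connected variety over $\CC(t)$ satisfy the same $\exists\forall$ formulas. The geometric ingredient is a converse to the Graber--Harris--Starr theorem over an arbitrary rationally connected base, which also answers a question of Graber, Harris, Mazur and Starr.
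\end{abstract}

\maketitle

\section{Introduction}

Whether the field $\CC(t)$ has a decidable theory has been unknown for more than sixty years~\cite{Rob}. The best known strategy for proving undecidability is to define a valuation ring. That would suffice, because Denef's elliptic curve~\cite{Den} supplies a definable set of functions whose values at a point are the integers.

A second strategy is to find a complicated structure on the constants. Scanlon~\cite{Sca} showed that the first candidate, $\CC$ with the set of $j$-invariants of CM elliptic curves, is stable and decidable. Dembner and Franklin~\cite{DF} and Conant, Freitag, Terry and Ye~\cite{CFTY} have since shown that $\CC(t)$ itself is unstable.

Less is known about what \emph{cannot} be defined. The closest earlier work is that of Koll\'ar~\cite{Kol08}, who proved that $\CC[t]$ is not diophantine and conjectured that a diophantine set containing the general polynomials of infinitely many degrees is cofinite. His results do not cover valuation rings, and we know of no such obstruction for formulas with alternating quantifiers.

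In this paper we give one, and it is insensitive to any structure on the constants. Call a subset of $\CC(t)^n$ \emph{small} if it lies in a countable union of algebraic families of bounded dimension. Every subset of $\CC^n$ is small, as is every countable set and every set of $\CC(t)$-points of an abelian variety. Let $\CC(t)^\sharp$ be the expansion of $\CC(t)$ by a predicate for each small set. Suppose that $D\subseteq\CC(t)$ is defined in $\CC(t)^\sharp$, with parameters, by a Boolean combination of $\exists\forall$ formulas. We prove that there are $\varepsilon>0$, an integer $c$ and a countable field $l\subseteq\CC$ such that $D$ contains all or none of the polynomials $x$ with
\[ \td\bigl(l(\text{coefficients of }x)/l\bigr)>(1-\varepsilon)\deg x+c . \]
It follows that $D$ is not a nontrivial valuation ring and is not $\CC[t]$. These statements come from Theorem~\ref{thm:main}, which treats points of any rationally connected variety.

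An alternation of quantifiers leads from the line to an arbitrary rationally connected variety $G$ over $\CC(t)$, and we must decide when a morphism $V\to G$ is onto on rational points. By the theorem of Graber, Harris and Starr~\cite{GHS}, it is onto over a dense open set if $V$ contains a \emph{pseudo-section}, that is, a subvariety dominating $G$ with rationally connected generic fibre. We prove the converse (Theorem~\ref{thm:converse}).

Graber, Harris, Mazur and Starr~\cite{GHMS} proved a converse for proper families over a complex base, tested on suitable curves of positive genus. They asked whether \emph{every} section over a very general, sufficiently positive curve lies in a pseudo-section \cite[Question 7.1]{GHMS}, \cite[Conjecture 1.2]{GS}. This was known for families of abelian varieties~\cite{GS}; see also~\cite{Qu}. We obtain it in general (Corollary~\ref{cor:ghms}). Degenerations to reducible curves are used in both \cite{GHMS} and \cite{Kol08}. What we add is a lower bound, from the minimal model program, for the degree of the relative canonical class on each component.

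We do not settle the decidability of $\CC(t)$, and we do not exclude definitions of valuations with more alternations of quantifiers.

Section~\ref{sec:background} collects the results we use from birational geometry. Section~\ref{sec:fibrations} gives criteria for a fibration to be birationally a product. In Section~\ref{sec:free} we construct the general points that we need and prove the converse theorem. Section~\ref{sec:law} contains the zero--one law and its consequences, and Section~\ref{sec:questions} explains where the method stops.

\section{Some background on rationally connected varieties}
\label{sec:background}

\begin{nota}
Put $K=\CC(t)$. A \emph{field of constants} is a countable algebraically closed subfield $l\subseteq\CC$. Note that $l(t)$ is algebraically closed in $K$. For a tuple $a$ from $K$, let $l\langle a\rangle$ be the least field of constants $l'\supseteq l$ with $a$ in $l'(t)$, and put $\delta(a/l)=\td(l\langle a\rangle/l)$. Thus $P\subseteq K^n$ is small when $\delta(\cdot/l)$ is bounded on $P$ for some $l$.

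A point of a variety over $F$, with values in an extension of $F$, is \emph{generic} if it lies over the generic point. ``Independent'' means algebraically independent.
\end{nota}

\begin{nota}
A finitely generated extension $E/F$ is \emph{rationally connected}, or RC, if it has a geometrically integral, rationally connected, smooth projective model. It is \emph{non-uniruled} if no geometric component of a model is uniruled. Finite extensions are non-uniruled. We call a variety RC if its function field is.
\end{nota}

For (R1)--(R3) see \cite{GHS}, \cite{KMM} and \cite[Chapter IV]{Kol96}.

\begin{itemize}
\item[(R1)] RC extensions are closed under base change, subextensions and towers.
\item[(R2)] Every finitely generated $E/F$ has an intermediate field $\nu(E/F)$ which is non-uniruled over $F$ and over which $E$ is RC. This is the maximal rationally connected quotient, and it commutes with base change.
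\item[(R3)] An RC variety over $K$ has a dense set of $K$-points. A smooth projective model over $\PP^1$ has a section with globally generated normal bundle.
\item[(R4)] If $R/F$ is non-uniruled and $F\subseteq F'$, then any compositum $RF'$ is non-uniruled over $F'$, since a rational curve through a generic point makes a variety uniruled. Hence if $R\subseteq E$ and $E/F'$ is RC, then $R\subseteq F'$.
\item[(R5)] Let $G$ be smooth, projective and RC over an algebraically closed field. There is an irreducible, $\Aut(\PP^1)$-invariant open set $W\subseteq\Hom(\PP^1,G)$ of very free curves such that $\tau\mapsto(\tau(0),\tau(\infty))$ is dominant onto $G\times G$ with geometrically irreducible generic fibre \cite{Kol03}, \cite{KS}.
\end{itemize}

We follow \cite{KM} for singularities of pairs and the cone theorem. We also use the following results.

\begin{itemize}
\item[(B1)] For klt pairs, flips and small $\mathbb Q$-factorializations exist. If $K_Y+\Delta$ is not pseudo-effective, some minimal model program ends with a Mori fibre space. If it is big over a base, some program over that base makes it relatively nef \cite{BCHM}.
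\item[(B2)] A smooth projective variety is non-uniruled if and only if its canonical class is pseudo-effective \cite{BDPP}.
\item[(B3)] Let $(Y,\Delta)$ be a log smooth projective klt pair and $Y\to\PP^1$ a surjection with connected fibres. If $K_Y+\Delta$ is pseudo-effective on the very general fibre, then $K_{Y/\PP^1}+\Delta$ is pseudo-effective \cite[Theorem 3.4]{CP}.
\item[(B4)] For each $n$ there is $\varepsilon(n)\in(0,1)\cap\mathbb Q$ with the following property. Let $Y$ be projective of dimension at most $n$, let $B\ne0$ be a reduced divisor, and let $1-\varepsilon(n)\le s<1$. If $B$ is $\mathbb Q$-Cartier and $(Y,sB)$ is log canonical, then so is $(Y,B)$. If $(Y,sB)$ is log canonical, then $K_Y+sB\not\equiv0$. These are cases of the ascending chain conditions in \cite[Theorems 1.1 and 1.5]{HMX}.
\item[(B5)] A non-uniruled variety has a smooth projective model $X$ such that $A=\Aut^0(X)$ is an abelian variety and the general members of any irreducible family of birational self-maps lie in one coset of $A$ \cite{Han}. The $A$-orbits map to $\Alb(X)$ with finite fibres \cite{Mat}.
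\end{itemize}

\begin{lem}\label{lem:count}
Let $a$ be a tuple from $K$, let $n=\td(l(t,a)/l(t))$, and let $Y\to\PP^1$ be a smooth projective model of $l(t,a)$ over $l$. Let $\sigma$ be the section of $Y_\CC$ given by $a$. Then pseudo-effective divisors have nonnegative degree on $\sigma$, and
\[ \delta(a/l)\le -K_{Y/\PP^1}\cdot\sigma+n . \]
If $l(t,a)/l(t)$ is non-uniruled, then $\delta(a/l)\le n$.
\end{lem}

\begin{proof}
The section $\sigma$ is a generic member of a family of sections, defined over $l$, which covers $Y$. This gives the first claim. It also shows that the normal bundle of $\sigma$ is generically generated by sections, hence globally generated, as the base is $\PP^1$. So it has $-K_{Y/\PP^1}\cdot\sigma+n$ independent sections, and this number bounds the dimension of the family. For the last claim, $K_{Y/\PP^1}$ is pseudo-effective by (B2) and (B3).
\end{proof}

\section{Fibrations with non-uniruled fibres}
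\label{sec:fibrations}

Our first lemma uses (B4) in the manner of \cite[Section 8]{DHP}.

\begin{lem}\label{lem:gap}
Let $Y$ be a smooth projective complex variety of dimension at most $n$, and let $g:Y\to\PP^1$ be a surjection whose general fibre $H$ has no uniruled component. Suppose that $D=g^{-1}(\infty)_{\rm red}$ has simple normal crossings, and put $\varepsilon=\varepsilon(n)$. If $K_Y+(1-\varepsilon)(D+H)$ is not pseudo-effective, then $Y$ is birational over $\PP^1$ to a product $\PP^1\times S$.
\end{lem}

\begin{proof}
Run the minimal model program to reach a $\mathbb Q$-factorial Mori fibre space $Y'\to S$ with general fibre $\Phi$. Let $D'$ and $H'$ be the transforms of $D$ and $H$. If $H'$ were numerically trivial over $S$, then $g$ would be constant on the uniruled variety $\Phi$, against the hypothesis. So $H'$ is ample over $S$. So is $D'$, which supports a divisor linearly equivalent to $H'$.

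Define $s>1-\varepsilon$ by $K_{Y'}+s(D'+H')\equiv_S0$. By (B4) the pair $(Y',D'+H')$ is log canonical. By (B4) on $\Phi$ we then have $s\ge1$. In particular $-(K_{Y'}+H')$ is ample over $S$.

Suppose that $\dim\Phi\ge2$, and let $H_1$ be the normalization of a component of $H'$ dominating $S$. By adjunction, $K_{H_1}$ is negative on general complete intersection curves in the fibres of $H_1\to S$. Then $H_1$ is uniruled \cite{MM}, a contradiction.

Thus $\Phi\cong\PP^1$, and $\Phi$ avoids the singular locus of $Y'$ and the indeterminacy locus of $g$. The positive integers $D'\cdot\Phi$ and $H'\cdot\Phi$ have sum at most $2$. So $g$ has degree one on $\Phi$.
\end{proof}

\begin{cor}\label{cor:unique}
If $g:Y\to\PP^1$ has non-uniruled fibres and $Y$ is covered by sections of $g$, then $Y$ is birational over $\PP^1$ to a product. Exactly one section passes through a very general point.
\end{cor}

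\begin{proof}
Pass to a resolution. A section $\sigma$ through a very general point is free, so $K_Y\cdot\sigma\le-2$, while $D\cdot\sigma\le H\cdot\sigma=1$. Lemma~\ref{lem:gap} applies. The factor $S$ is non-uniruled, which gives uniqueness.
\end{proof}

The next lemma applies to all curves, including those which miss the general points.

\begin{lem}\label{lem:nef}
Let $g:Y\to\PP^1$ be a surjection from a normal projective variety, with general fibre $H$. Let $\cM$ be a linear system without fixed components, and let $\Delta$ be a general member of $\cM$ multiplied by a rational $\eta\in(0,1)$. Suppose that $(Y,\Delta)$ is terminal and that $K_Y+\Delta$ is $g$-nef. Then $K_Y+\Delta+2H$ is nef. Moreover $K_Y+\Delta+H$ is nef unless $Y$ is covered by sections of $g$.
\end{lem}

\begin{proof}
We may assume that $Y$ is $\mathbb Q$-factorial. Let $\varphi$ be the contraction of a $(K_Y+\Delta+H)$-negative extremal ray. No curve in a fibre of $g$ is contracted. Hence $H$ is $\varphi$-ample and the fibres of $\varphi$ have dimension at most one. Write $K_Y+\Delta+\lambda H\equiv_\varphi0$, with $\lambda>1$.

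If $\varphi$ is of fibre type, its general fibre $\Phi\cong\PP^1$ satisfies
\[ \lambda H\cdot\Phi=-(K_Y+\Delta)\cdot\Phi\le2 . \]
So $\Phi$ is a section and $\lambda\le2$. Both assertions follow once we exclude birational $\varphi$.

If $\varphi$ is birational, let $Y^+$ be the divisorial contraction or the flip. No component of the general $\Delta$ is contracted, so $Y^+$ is terminal and therefore smooth in codimension two. The transform of the pencil $|H|$ defining $g$ has a base point. Indeed, a contracted curve meets every member, and a flipped curve is negative against every member. As $Y^+$ is $\mathbb Q$-factorial, the base locus has codimension two.

Let $E$ be the divisor obtained by blowing up a generic point of the base locus. The step from $Y$ to $Y^+$ is crepant for $K_Y+\Delta+\lambda H$, so
\[ a(E,Y,\Delta+\lambda H)=a(E,Y^+,\Delta^++\lambda H^+)\le1-\lambda<0 . \]
But a general $H$ does not contain the centre of $E$, and a general $\Delta$ does not have $E$ as a component. The left side is therefore $a(E,Y,\Delta)\ge0$, a contradiction.
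\end{proof}

\begin{prop}\label{prop:product}
Let $G$ be a smooth projective RC variety over a countable field $F$, and choose $W$ for $G_{\overline F}$ as in \textup{(R5)}. Let $R/F(G)$ be non-uniruled, with projective model $f:Y\to G$. Assume one of the following.
\begin{enumerate}
\item[(a)] For generic $\tau\in W$, some component of $Y_\tau=Y\times_{G,\tau}\PP^1$ is covered by sections over $\PP^1$.
\item[(b)] For some field $\Omega\supseteq F$, the field $R$ embeds in $\Omega(G)$ over $F(G)$.
\end{enumerate}
Then $R_0=\nu(R/F)$ is independent of $F(G)$ over $F$, and $R=R_0(G)$.
\end{prop}

\begin{proof}
By (R2) we may replace $F$ by $\overline F\subseteq\CC$, and $Y$ by a smooth model of one component. It is enough to show that $Y$ is birational over $G$ to some $G\times T$, since $T$ is then the maximal rationally connected quotient of $Y$. Condition (b) says that $Y$ is covered by rational sections of $f$, so it implies (a). Assume (a).

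Let $y\in Y$ be generic, let $p=f(y)$, and let $W_p$ consist of the $\tau\in W$ with $\tau(0)=p$. The variety $Y\times_GW$ has only one component dominating $G$. So by (a), a generic $\tau\in W_p$ has a lift $\tilde\tau$ with $\tilde\tau(0)=y$. By Corollary~\ref{cor:unique} this lift is unique, and hence depends rationally on $\tau$.

Let $P$ be the closure of the set of points $\tilde\tau(\infty)$. It contains a generic point of $Y$. By (R5), the map $P\to G$ is dominant with irreducible general fibre $P_q$. Thus $P$ gives a rational section of the Stein factorization of $f$, and the general fibre $Y_q$ of $f$ is irreducible. We claim that $P_q$ is a point.

Each generic $Y_\tau$ is birationally a product, so it gives a birational map $Y_p\dashrightarrow Y_{\tau(\infty)}$ taking $y$ to $\tilde\tau(\infty)$. The curves with $\tau(\infty)=q$ form an irreducible family. By (B5), on a suitable model of $Y_q$ the general points of $P_q$ lie in one orbit of $\Aut^0$. Hence $P_q\to\Alb(Y_q)$ is generically finite onto its image.

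On the open set where $f$ is smooth, the local system $R^1f_*\mathbb Q$ is trivial along a general $\tau$. Transport from $0$ to $\infty$ therefore trivializes its pullback under $\tau\mapsto\tau(\infty)$ on an open subset of $W_p$. This map has irreducible generic fibre, so it is surjective on fundamental groups, and the local system is trivial. By the theorem of the fixed part \cite[4.1.1]{Del}, the map $\Alb(Y_q)\to\Alb(Y)$ has finite kernel. But the general points of $P$ are joined to $y$ by rational curves, so $P$ maps to a point of $\Alb(Y)$. This proves the claim.

Thus $Y$ is covered by rational sections of $f$. Two of them which take $p$ to $y$ agree along a generic $\tau\in W_p$, so they coincide. A covering component $T$ of the space of rational sections therefore gives a birational map $G\times T\dashrightarrow Y$.
\end{proof}

\section{Free points and pseudo-sections}
\label{sec:free}

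\begin{nota}\label{nota:free}
Let $l$ be a field of constants and $F=l(t)$. A tuple $a$ from $K$ is \emph{$N$-free over $l$} if $F(a)/F$ is RC and the following holds. Whenever $R\subseteq K$ is a non-uniruled extension of $F(a)$ of transcendence degree at most $N$, we have $R=R_0(a)$ for some field $R_0\supseteq F$ independent of $F(a)$ over $F$.

In that case let $E\subseteq K$ be any finitely generated extension of $F(a)$ of transcendence degree at most $N$. Applying the definition to $\nu(E/F(a))$ gives a field $E_0\subseteq E$ such that
\begin{equation}\label{eq:E0}
E_0/F\text{ is non-uniruled},\quad E_0\text{ is independent of }F(a),\quad E/E_0(a)\text{ is RC}.
\end{equation}
By (R1), the extension $E/E_0$ is RC as well.
\end{nota}

\begin{prop}\label{prop:poly}
Put $\varepsilon=\varepsilon(N+1)$. A polynomial $x$ of degree $d$ with $\delta(x/l)>(1-\varepsilon)d+N+1$ is $N$-free over $l$.
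\end{prop}

\begin{proof}
As $\delta(x/l)>0$, the element $x$ is transcendental over $F$. Let $R$ be as in Notation~\ref{nota:free}. Choose a smooth projective model $Y$ of $R$ over $l$ on which $t$, $x$ and $x/t^d$ are morphisms to $\PP^1$. Let $D$ be the sum of the polar components of $x$ which dominate the $t$-line. We may assume that $D$ has simple normal crossings. Let $H$ be a general fibre of $x$, and let $\sigma$ be the section given by $R\subseteq K$.

We have $H\cdot\sigma=d$. We also have $D\cdot\sigma=0$: both $x$ and $x/t^d$ are infinite along $D$, and one of them is finite at each point of $\sigma$.

If $K_Y+(1-\varepsilon)(D+H)$ were pseudo-effective on the very general fibre of $t$, then (B3) and Lemma~\ref{lem:count} would give
\[ \delta(x/l)\le-K_{Y/\PP^1}\cdot\sigma+N+1\le(1-\varepsilon)d+N+1 . \]
So it is not, and by Lemma~\ref{lem:gap} that fibre is birationally a product over the $x$-line. Now apply Proposition~\ref{prop:product}(b) with $G=\PP^1$.
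\end{proof}

\begin{prop}\label{prop:exist}
For every $N$, every RC variety $G$ over $F=l(t)$ has a generic $K$-point which is $N$-free over $l$.
\end{prop}

\begin{proof}
We may assume that $G$ is smooth and projective of dimension $n\ge1$. Choose a smooth projective model $\cG\to\PP^1$ over $l$, and a family $W$ as in (R5) on its geometric generic fibre.

We first construct the point. By (R3), take a free section $\tau_0$ which is generic over $l$ in its deformation space. Attach to it, at sufficiently general points, curves $\tau_1,\dots,\tau_{N+1}$ lying in fibres, each of which is a generic member of $W$. All components of this comb are free. So it is a smooth point of the stack of genus zero stable maps, and it can be smoothed.

Let $M$ be the component containing the comb. It is defined over $l$, and its generic point is a free section. Let $b\in G(K)$ be given by a complex point of $M$ generic over $l$. Then $b$ is a generic point of $G$, and
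\begin{equation}\label{eq:dim}
\delta(b/l)=\dim M=-K_{\cG/\PP^1}\cdot b+n .
\end{equation}

Now let $R\subseteq K$ be non-uniruled over $F(b)$, of transcendence degree at most $N$. Take a smooth projective model $Y_0\to\cG$ of $R$, with section $\sigma$ lifting $b$. Comparing \eqref{eq:dim} with Lemma~\ref{lem:count} gives $K_{Y_0/\cG}\cdot\sigma\le N$.

Choose a general very ample divisor $A$ on $Y_0$ and a rational $\eta\in(0,1)$ with $\eta A\cdot\sigma<1$. By (B2), the divisor $K_{Y_0}+\eta A$ is big over $\cG$. Its minimal model program over $\cG$ ends with a terminal pair $(Y,\Delta)$ and a morphism $f:Y\to\cG$ such that
\[ L=K_Y+\Delta-f^*K_\cG \]
is $f$-nef. Here $\Delta$ is $\eta$ times a general member of the transform $\cM$ of $|A|$. On a common resolution, the pullback of $K_{Y_0/\cG}+\eta A$ exceeds that of $L$ by an effective divisor defined over $l$. Since $\sigma$ meets the generic point,
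\begin{equation}\label{eq:upper}
L\cdot\sigma<N+1 .
\end{equation}

The closure over $l$ of $\sigma$ in the space of stable maps to $Y$ is proper, so it maps onto $M$. Choose a point over the comb. We obtain
\[ \sigma\equiv\tilde\tau_0+\tilde\tau_1+\dots+\tilde\tau_{N+1}+C, \]
where $\tilde\tau_i$ lifts $\tau_i$, and $C$ is effective and contracted by $f$.

Put $Y_i=Y\times_{\cG,\tau_i}\PP^1$. Up to parametrization, $\tau_i$ is a generic member of a complete family of free curves, and the evaluation map of such a family is smooth. Thus $Y_i$ is a generic fibre of a family whose total space is smooth over $Y$. It follows that $(Y_i,\Delta)$ is terminal, that $\cM$ has no fixed component on $Y_i$, and that every component of $Y_i$ dominates $\PP^1$. Moreover $L$ restricts to $K_{Y_i}+\Delta+2H$, where $H$ is a fibre of $Y_i\to\PP^1$.

Lemma~\ref{lem:nef} gives $L\cdot\tilde\tau_0\ge0$, and we have $L\cdot C\ge0$. Suppose that for all $i\ge1$ no component of $Y_i$ is covered by sections. The same lemma then gives $L\cdot\tilde\tau_i\ge H\cdot\tilde\tau_i=1$ for each such $i$, which contradicts \eqref{eq:upper}. So Proposition~\ref{prop:product}(a) applies, and $R=R_0(b)$.
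\end{proof}

\begin{thm}\label{thm:converse}
Let $V\to G$ be a morphism of varieties over $\CC(t)$, with $G$ rationally connected. The image of $V(K)$ contains $U(K)$ for some dense open $U\subseteq G$ if and only if $V\to G$ has a pseudo-section.
\end{thm}

\begin{proof}
A pseudo-section has RC fibres over a dense open set, and these have $K$-points by (R3).

Conversely, let everything be defined over $F=l(t)$. Let $b\in U(K)$ be generic and $(\dim V)$-free over $l$, and let $v\in V(K)$ lie over $b$. Apply \eqref{eq:E0} to $E=F(v)$. As $E_0$ is independent of $F(b)$, the field $E_0(b)=E_0(G)$ embeds in $K(G)$. Base change of $E/E_0(G)$ gives an RC extension of $K(G)$ in which the generic fibre of $V\to G$ has a point. The closure of this point is a pseudo-section.
\end{proof}

\begin{cor}\label{cor:ghms}
Let $\rho:B\to\PP^n$ be a dominant, generically finite morphism of complex varieties, and let $m\ge0$. There is $e$ with the following property. For every quasi-projective $X\to B$ with fibres of dimension at most $m$, and for a very general map $\PP^1\to\PP^n$ of degree $e$, every rational section of $X$ over the curve $B\times_{\PP^n}\PP^1$ takes values in a pseudo-section of $X\to B$.
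\end{cor}

\begin{proof}
Shrink $B$ so that it is finite \'etale over an open set $U\subseteq\PP^n$. Let $X'\to U$ be the Weil restriction of $X$, and put $N=m\deg\rho$. A pseudo-section of $X'$ yields one of $X$ by base change and evaluation, so it suffices to treat $X'$.

Let the data be defined over $l$. For $G=\PP^n$, the proof of Proposition~\ref{prop:exist} shows that a generic map $b$ of some degree $e=e(n,N)$ is $N$-free over $l$. A section over the curve is a point $v\in X'(K)$ above $b$. Put $R=\nu(l(v)/l(b))$.

By (R4) and freeness, $R\cdot l(t)=\Omega(b)$ with $\Omega$ independent of $b$. By Proposition~\ref{prop:product}(b) over $l$, we have $R=R_0(b)$, with $R_0/l$ non-uniruled and independent of $b$. Since $K/\CC$ is RC, (R4) gives $R_0\subseteq\CC$. Let $S$ be a model of $R_0$, and let $s\in S(\CC)$ be the point given by this inclusion. The locus of $v$ over $l$ maps rationally to $U\times S$ with RC generic fibre. Its fibre over $s$ is a pseudo-section containing $v$.
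\end{proof}

\section{The zero--one law}
\label{sec:law}

\begin{nota}
A tuple $a$ is \emph{$r$-robust over $l$} if $l(t,a)$ is independent of $l'(t)$ over $l(t)$ for every field of constants $l'\supseteq l$ with $\td(l'/l)\le r$. It is then $(r-e)$-robust over any $l'$ with $\td(l'/l)=e\le r$.

Write $a\cong_la'$ if $a\mapsto a'$ extends to an $l(t)$-isomorphism $l(t,a)\to l(t,a')$. These fields are regular over $l(t)$. So if both are independent of $l'(t)$, then $a\cong_la'$ implies $a\cong_{l'}a'$.
\end{nota}

\begin{lem}\label{lem:base}
If $a$ is $N$-free over $l$, then it is $N$-robust over $l$. It is $(N-e)$-free over any field of constants $l'\supseteq l$ with $\td(l'/l)=e\le N$.
\end{lem}

\begin{proof}
Let $R\subseteq K$ be non-uniruled over $l'(t,a)$, of transcendence degree at most $N-e$. Write $R=l'E$ with $E=l_1(t,a,b)$, where $l_1\subseteq l'$ is finitely generated over $l$ and contains a transcendence basis. After a finite extension we may assume that $l_1/l$ is non-uniruled.

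Take $E_0$ as in \eqref{eq:E0}. By (R4) we have $l_1\subseteq E_0$. So $l'(t)$ is independent of $l(t,a)$; taking $R=l'(t,a)$, this proves robustness. Also $R$ is RC over $l'E_0(a)$ and non-uniruled over $l'(t,a)$. By (R4) again, $R=l'E_0(a)$, and $l'E_0$ is independent of $l'(t,a)$ over $l'(t)$.
\end{proof}

\begin{lem}\label{lem:lift}
Let $G$ be an RC variety over $l(t,a)$ and let $N\ge0$. There is a generic $K$-point $b$ of $G$ with the following properties. If $a$ is $N$-robust over $l$, then so is $(a,b)$. If $a$ is $N$-free over $l$, then so is $(a,b)$.
\end{lem}

\begin{proof}
Put $l_1=l\langle a\rangle$. By Proposition~\ref{prop:exist}, choose $b$ generic over $l_1(t)$ and $N$-free over $l_1$. By Lemma~\ref{lem:base}, $b$ stays generic when $l_1$ is enlarged by transcendence degree at most $N$. This gives the claim about robustness.

Suppose that $a$ is $N$-free, and let $R\subseteq K$ be non-uniruled over $l(t,a,b)$, of transcendence degree at most $N$. By (R4) and the freeness of $b$, we have $l_1R=\Omega(b)$ with $\Omega\supseteq l_1(t)$ independent of $b$. Proposition~\ref{prop:product}(b), over the field $l(t,a)$, gives $R=R_1(b)$. Here $R_1$ is non-uniruled over $l(t,a)$ and independent of $b$. By the freeness of $a$, we have $R_1=R_0(a)$ with $R_0$ independent of $a$. Hence $R=R_0(a,b)$ with $R_0$ independent of $(a,b)$. Finally, $l(t,a,b)/l(t)$ is RC by (R1).
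\end{proof}

\begin{lem}\label{lem:hull}
Let $a$ be $(m+1)(m+r)$-free over $l$ and let $b\in K^m$. There is a field of constants $l'\supseteq l$ with $\td(l'/l)\le m(m+r)$ such that $l'(t,a,b)/l'(t,a)$ is RC and $(a,b)$ is $r$-robust over $l'$.
\end{lem}

\begin{proof}
Put $E=l(t,a,b)$. If $E/l(t,a)$ is not RC, then the field $E_0$ of \eqref{eq:E0} has transcendence degree between $1$ and $m$ over $l(t)$. By Lemma~\ref{lem:count}, it lies in $l_1(t)$ for some $l_1$ with $\td(l_1/l)\le m$. Passing to $l_1$ lowers $\td(E/l(t))$. If $(a,b)$ is not $r$-robust, then by definition an extension of transcendence degree at most $r$ does the same.

Repeat as long as either conclusion fails. By Lemma~\ref{lem:base}, during the first $m$ steps the tuple $a$ remains $(m+r)$-free, and its transcendence degree does not change. Each step therefore lowers $\td(E/l(t,a))$, which is initially at most $m$. So there are at most $m$ steps.
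\end{proof}

\begin{thm}\label{thm:main}
For all $m$ and $r$ there is $N$ with the following property. Let
\[ \varphi(x)=\exists y\,\forall w\,\psi(x,y,w) \]
be a formula of $\CC(t)^\sharp$ with parameters in $l(t)$, where $\psi$ is quantifier-free and $y,w$ are $m$-tuples. Suppose that $\delta(\cdot/l)\le r$ on each small set named in $\psi$. If $a$ and $a'$ are $N$-free over $l$ and $a\cong_la'$, then $\varphi(a)$ holds if and only if $\varphi(a')$ does.
\end{thm}

\begin{proof}
Put
\[ r_1=m(m+r)+r,\qquad N_1=(m+1)(m+r),\qquad N=(m+1)(m+r_1)+N_1 . \]
Suppose that $\forall w\,\psi(a,b,w)$ holds. By Lemma~\ref{lem:hull}, there is $l_1$ such that $l_1(t,a,b)/l_1(t,a)$ is RC and $(a,b)$ is $r_1$-robust over $l_1$. By Lemma~\ref{lem:base}, we have $a\cong_{l_1}a'$, and $a'$ is $N_1$-free over $l_1$. Transport the RC extension to $l_1(t,a')$ and apply Lemma~\ref{lem:lift}. This gives $b'$ such that $(a',b')\cong_{l_1}(a,b)$ and $(a',b')$ is $N_1$-free over $l_1$.

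Let $c'\in K^m$ be arbitrary. We must prove $\psi(a',b',c')$. By Lemma~\ref{lem:hull}, there is $l_2$ with $\td(l_2/l_1)\le m(m+r)$ such that $l_2(t,a',b',c')/l_2(t,a',b')$ is RC and $(a',b',c')$ is $r$-robust over $l_2$. By the choice of $r_1$ and $N_1$, we have $(a,b)\cong_{l_2}(a',b')$, and $(a,b)$ is $r$-robust over $l_2$. Lemma~\ref{lem:lift} now gives $c$ such that $(a,b,c)$ is $r$-robust over $l_2$ and
\[ (a,b,c)\cong_{l_2}(a',b',c'). \]

This isomorphism preserves polynomial equations over $l(t)$. It also preserves the new predicates, in both directions. Indeed, suppose that on either side a tuple $u$ of values of terms lies in one of the named small sets. Then $\delta(u/l_2)\le r$. Robustness forces $u$ to be algebraic over $l_2(t)$, so $u$ lies in $l_2(t)$ and is fixed by the isomorphism.

Since $\psi(a,b,c)$ holds, so does $\psi(a',b',c')$. Thus $\varphi(a)$ implies $\varphi(a')$, and the converse follows by symmetry.
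\end{proof}

For the rest of this section, \emph{$\exists\forall$-constructible} means definable in $\CC(t)^\sharp$, with parameters, by a Boolean combination of $\exists\forall$ formulas.

\begin{cor}\label{cor:law}
If $D\subseteq\CC(t)$ is $\exists\forall$-constructible, then there are $l$, $\varepsilon>0$ and $c$ such that $D$ contains all or none of the polynomials $x$ with $\delta(x/l)>(1-\varepsilon)\deg x+c$.
\end{cor}

\begin{proof}
For suitable $\varepsilon$ and $c$, these polynomials are $N$-free by Proposition~\ref{prop:poly}. They are all transcendental over $l(t)$. Apply Theorem~\ref{thm:main} to each formula in the Boolean combination.
\end{proof}

\begin{cor}\label{cor:val}
No nontrivial valuation ring of $\CC(t)$ is $\exists\forall$-constructible, and neither is any proper additive subgroup containing $\CC[t]$.
\end{cor}

\begin{proof}
Call the polynomials in Corollary~\ref{cor:law} \emph{large}. Let $J\supseteq\CC[t]$ be an $\exists\forall$-constructible subgroup, and let $q$ be a nonzero polynomial. The group $qJ$ is $\exists\forall$-constructible. It contains the generic multiples of $q$ of high degree, which are large. So it contains all large polynomials. Every polynomial is a difference of two large ones, so $q^{-1}\CC[t]\subseteq J$. As $q$ was arbitrary, $J=K$.

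Let $\mathcal O$ be a nontrivial valuation ring. Replacing $t$ by $1/t$ if necessary, assume that $t\in\mathcal O$. If $\CC\subseteq\mathcal O$, the first part applies. Otherwise choose $\gamma\in\CC\smallsetminus\mathcal O$. Each nonzero complex number or its inverse lies in $\mathcal O$. So $\mathcal O$ contains polynomials $x$ of every degree whose coefficients are independent over $l(\gamma)$. In high degree both $x$ and $x+\gamma$ are large, but only $x$ lies in $\mathcal O$.
\end{proof}

\begin{cor}
In the function field of any complex curve, no Boolean combination of $\exists\forall$ ring formulas with parameters defines a nontrivial valuation ring. In $\CC(t)^\sharp$, no $\exists\forall$ formula defines the graph of $d/dt$ or of $x(t)\mapsto x(t+1)$.
\end{cor}

\begin{proof}
A choice of basis interprets a finite extension of $K$ in $K$ without quantifiers, and a nontrivial valuation restricts nontrivially to $K$. For the second statement, the images of $x\mapsto dx/dt$ and $x\mapsto x(t+1)-x(t)$ would be $\exists\forall$-definable. Both are subgroups which contain $\CC[t]$ and omit $1/t$.
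\end{proof}

\section{Questions on other sets definable in $\CC(t)$}
\label{sec:questions}

The two sides in the proof of Theorem~\ref{thm:main} play different roles. We choose $(a',b')$ to be free, but $(a,b)$ is given and need not be. For a further alternation, one would like to enlarge $(a,b)$ to a free tuple at the cost of boundedly many constants.

With our definition this is not always possible. Let $n=p_1\cdots p_s$ be a product of distinct primes, and let
\[ b=u^n\prod_{i=1}^s(t-\gamma_i)^{n/p_i}, \]
where the $\gamma_i$ are independent constants and $u$ is a generic polynomial of high degree. Then $b/(t-\gamma_i)^{n/p_i}$ has a $p_i$-th root in $K$, so each $\gamma_i$ gives a separate failure of freeness. We do not know whether a single formula can detect such extensions of unbounded degree.

\begin{question}
Does Corollary~\ref{cor:law} hold for every set definable in $\CC(t)$?
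\end{question}

A positive answer would show that no nontrivial valuation is definable at all. It would not by itself give decidability, just as Theorem~\ref{thm:main} holds in the undecidable structure $\CC(t)^\sharp$. The following would remain.

\begin{question}
Is the ring $\mathbb Z$ interpretable in the structure that $\CC(t)$ induces on its small definable sets?
\end{question}

\end{document}
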